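\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\qedsymbol}{Q.E.D.}

\newcommand{\C}{\mathcal C}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\Z}{\mathcal Z}
\newcommand{\al}{\mathfrak a}
\newcommand{\one}{\mathbf 1}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\FP}{\operatorname{FPdim}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\Kup}{\operatorname{Kup}}
\newcommand{\an}{\mathsf S}

\title{Open book traces from finite tensor categories and Dehn surgery
formula for framed 3-manifold invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

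\begin{document}
\maketitle

\begin{abstract}
We define an invariant of closed framed 3-manifolds from an arbitrary finite
tensor category $\C$ over an algebraically closed field. It is the trace of the
monodromy of an open book on a skein object of the page. The category need not
be semisimple, unimodular or pivotal. We prove a Dehn surgery formula for this
trace, which identifies it with a Reshetikhin-Turaev type invariant of the
Drinfeld center of $\C$. For a spherical category, the trace is the Turaev-Viro
invariant or its chromatic generalization. For the modules over any finite
dimensional Hopf algebra, it is the Kuperberg invariant. This proves Sawin's
conjecture relating that invariant to the quantum double, and shows that all
Kuperberg invariants are gauge invariants. In the Appendix, we show that the
framing correction in the formula depends only on the center.
\end{abstract}

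\section{Introduction}

Kawahigashi, Sato and Wakui \cite{KSW} proved that the Turaev-Viro-Ocneanu
invariant of a unitary fusion category arising from a subfactor equals the
Reshetikhin-Turaev invariant of its quantum double. Turaev and Virelizier
\cite{TV}, and Kirillov and Balsam \cite{KB}, extended this to spherical fusion
categories and to the associated TQFT's. Without semisimplicity, the state sum
is replaced by the chromatic invariant of \cite{CGPT,CGPV}, and the surgery
invariant by that of Lyubashenko \cite{Ly}. Reina \cite{Re} identified these two
for spherical Hopf algebras, and very recently Bridges, Cui and Geer \cite{BCG}
did so for all spherical finite tensor categories. For mapping class group
representations, see \cite{MSWY}.

In all these identities of invariants, the category is unimodular and pivotal,
and its center is a ribbon category. A general finite tensor category has none
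of these properties, and one then expects invariants of \emph{framed} manifolds
\cite{DSPS}. Kuperberg \cite{Ku} constructed such an invariant from every finite
dimensional Hopf algebra $H$. Sawin \cite{Sa} constructed a surgery invariant
from the quantum double of $H$ and conjectured that the two agree. Chang and Cui
\cite{CC} proved an identity of this kind when $H$ is double balanced, so that
the double is ribbon, for a suitably chosen framing. For general $H$ it has also
been open whether the Kuperberg invariant depends only on the tensor category of
$H$-modules \cite[Question 1.1]{CNW}. This ``gauge invariance'' has been
verified for lens spaces and some further manifolds \cite{CNW,CWZ}.

In this paper we prove the identity of the two invariants for every finite
tensor category $\C$, in any characteristic, and for every framing. We first
present framed 3-manifolds by open books whose monodromy $f$ preserves a vector
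field on the page (Lemma \ref{exist}). Such an $f$ acts on an object $A$ of $\C$
built from diagrams on the page. This action has a canonical trace $\Tr(f)$,
although $\C$ has no pivotal structure. We show that the diagrams colored by the
center $\Z(\C)$ form the full matrix algebra of $A$ (Proposition \ref{matrix}).
This gives a formula for traces (Proposition \ref{trace}) and a formula for Dehn
twists (Proposition \ref{twist}). It follows that $\Tr(f)$, suitably normalized,
is a topological invariant and equals the surgery invariant of $\Z(\C)$ (Theorem
\ref{main}). We then identify the trace directly with the chromatic invariant
when $\C$ is spherical (Theorem \ref{sph}), which recovers the identities for
closed manifolds in \cite{KSW,TV,BCG}, and with the Kuperberg invariant when
$\C=H\text{-mod}$ (Theorem \ref{kup}). Sawin's conjecture and gauge invariance
follow (Corollary \ref{final}). We do not construct a functor on a category of
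framed cobordisms.

Several ingredients come from earlier work. Skein objects are adapted from
\cite{BZBJ}, and diagrams on framed surfaces from \cite{KST}. In the semisimple
case, the use of a matrix algebra of skeins to express Dehn twists goes back to
Roberts \cite{Ro}. The relation between the punctured torus and the Heisenberg
double is well known; see \cite{BJ}. Framed manifolds built from framed mapping
classes appear in \cite{RW}. Particular Kuperberg invariants were written as
linear traces in \cite{CNW,CWZ}.

\section{Framed open books and Dehn surgery}

In this section we translate open books into surgery on even links, keeping
track of the framing.

\medskip\noindent
{\bf Conventions on framings.}
All 3-manifolds $M$ are closed, connected and oriented. We use the following
facts from \cite{KM}. If $\varphi$ is a framing of $M=\partial W$, then
$h(\varphi)=p_1(W,\varphi)-3\sigma(W)$ does not depend on $W$. The framings
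inducing a given spin structure are permuted simply transitively by $\mathbb Z$,
and $h(\varphi+d)=h(\varphi)+4d$. We fix a framing $\varphi_0$ of $S^3$.

A framed link $L\subset S^3$ is \emph{even} if all its framings are even. Then
the 4-manifold $W_L$ obtained by attaching 2-handles to $B^4$ along $L$ is spin,
so $L$ presents a spin 3-manifold. For a framing $\varphi$ inducing this spin
structure, we put
\[
p(L,\varphi)=p_1(W_L,\varphi)-p_1(B^4,\varphi_0)
=h(\varphi)-h(\varphi_0)+3\sigma(L).
\]

A \emph{framed surface} is a compact connected oriented surface $S$ with a
nowhere vanishing vector field $\xi$ and a marked interval $I\subset\partial S$
along which $\xi$ points inward. We draw it as a rectangle $D$ with bands
attached to the top side, where $I$ lies on the bottom side and $\xi$ points
upward in $D$. The boundary connected sum $S\natural S'$ places the rectangles
side by side.

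Let $S_1$ have two bands, with feet in the order $1,2,1,2$, whose cores close up
to curves $\gamma_1,\gamma_2$ of winding number zero. Let $S_g$ be the sum of
$g$ copies of $S_1$, with curves $\gamma_1,\dots,\gamma_{2g}$. The spin
structure defined by $\xi$ on $S_g$ has Arf invariant $g\bmod 2$. Let $\Gamma_g$
be the group of mapping classes of $S_g$ preserving $\xi$ up to homotopy, both
relative to the boundary. Such a homotopy is unique up to homotopy. A
nonseparating simple closed curve $\gamma$ of winding number zero is called
\emph{admissible}. The right-handed Dehn twist $t_\gamma$ then lies in
$\Gamma_g$. We use three known results.
\begin{enumerate}
\item[(T1)] For $g\ge5$, the admissible twists generate $\Gamma_g$ \cite{CS}.
\item[(T2)] For $g\ge7$, the abelianization of $\Gamma_g$ is $\mathbb Z/24$
\cite{RW}.
\item[(T3)] On a surface of genus at least $2$ with one boundary component,
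nowhere vanishing vector fields with given boundary values are classified up to
homotopy and diffeomorphism by the Arf invariant \cite{RW}.
\end{enumerate}

For $f\in\Gamma_g$, let $M_f$ be the open book obtained from
$S_g\times[0,1]/(y,1)\sim(f(y),0)$ by filling in the binding. Exactly one spin
structure $s_f$ of $M_f$ restricts to that of $\xi$ on a page. Indeed, the
latter extends in two ways to the mapping torus, and the two extensions differ
on the meridian of the binding.

\begin{lem}\label{exist}
Every spin 3-manifold is of the form $(M_f,s_f)$.
\end{lem}

\begin{proof}
Choose a framing $(b_1,b_2,b_3)$ inducing the spin structure. By the theorem of
Lutz and Martinet \cite{Ge}, the plane field $b_3^\perp$ is homotopic to a
contact structure. By Giroux's theorem \cite{Gi}, this is supported by an open
book with connected binding. So after a homotopy of the framing, $b_1$ and $b_2$
are tangent to the pages away from the binding. The monodromy then preserves the
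homotopy class of $b_1$ on a page $S$. It does so relative to the boundary,
because $H^1(S,\partial S)\to H^1(S)$ is injective.

The fiber surfaces of the torus knots of types $(2,3)$ and $(2,5)$ are
neighborhoods of chains of curves, and their monodromies are products of twists
about these curves. Frame them so that the curves are admissible. They have
genus $1$ and $2$, and both have Arf invariant $1$. By taking connected sums
with these open books of $S^3$, we arrange that $S$ has genus $g\ge2$ and Arf
invariant $g\bmod2$. Now apply (T3).
\end{proof}

Put $f_0=t_{\gamma_1}\cdots t_{\gamma_{2g}}$. Then $M_{f_0}=S^3$, and the
binding is a connected sum of trefoils. Homotope $\varphi_0$ so that on a collar
$S_g\times[0,1]$ of a page it consists of $\xi$, its rotation by a right angle,
and the normal vector. Cut along the page and reglue so that the monodromy
becomes $f$. Since $f_0^{-1}f$ preserves $\xi$, we obtain a framing $\varphi_f$
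of $M_f$ inducing $s_f$. The \emph{stabilization}
$f\mapsto f\natural(t_{\gamma_1}t_{\gamma_2})\in\Gamma_{g+1}$ does not change
$(M_f,\varphi_f)$, since the same regluing is done in the same part of $S^3$.

Suppose that
\begin{equation}\label{word}
f=f_0\,t_{\delta_1}^{\epsilon_1}\cdots t_{\delta_m}^{\epsilon_m},\qquad
\epsilon_i=\pm1,\qquad n=\epsilon_1+\dots+\epsilon_m,
\end{equation}
with admissible curves $\delta_i$. Place the $\delta_i$ at decreasing heights in
the collar, and give $\delta_i$ the framing $-\epsilon_i$ relative to the page.
We call the resulting link in $S^3$ the \emph{link of the word} (\ref{word}).

\begin{lem}\label{surgery}
The link $L$ of the word (\ref{word}) is even, presents $(M_f,s_f)$, and
satisfies $p(L,\varphi_f)=-2n$.
\end{lem}

\begin{proof}
By Lickorish's argument, surgery on $\delta_i$ turns a collar into the mapping
cylinder of $t_{\delta_i}^{\epsilon_i}$, so $L$ presents $M_f$. The page framing
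of an admissible curve induces the nonbounding spin structure on it, so this
framing is odd in $S^3$. Hence $L$ is even. The spin structure it presents
agrees with that of $\xi$ on a page, so it is $s_f$.

The cobordism $W_L\setminus B^4$ has a product framing away from the handles, so
$p(L,\varphi_f)$ is a sum of one local term for each handle. For $\epsilon_i=1$,
the local piece is a 4-ball fibered by annuli over a disk, with one Lefschetz
singular point. On its boundary, the framing is the complex trivialization given
by $\xi$ and a horizontal vector field. The relative class $c_1$ vanishes in a
ball, and the relative class $c_2$ is $1$, the index of the singular point. So
the local term is $c_1^2-2c_2=-2$. For $\epsilon_i=-1$ the orientation is
reversed, and the term is $2$.
\end{proof}

By (T1) and stabilization, the lemma shows that $\varphi_f$ is independent of
the homotopy of $\varphi_0$ chosen above. It also shows that starting from
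$\varphi_0+e$ would give $\varphi_f+e$.

\begin{cor}\label{two}
{\rm(1)} For $g\ge7$, there is a word (\ref{word}) for $f_0$ with $n=24$. Its
link $L_0$ presents $S^3$ and has signature $-16$.

{\rm(2)} For $f=t_{\gamma_1}t_{\gamma_2}^{-1}\in\Gamma_1$, we have
$(M_f,\varphi_f)=(S^3,\varphi_0+1)$.
\end{cor}

\begin{proof}
(1) By (T2), $t_{\gamma_1}^{24}$ is a product of commutators, and by (T1) this
product is a word in admissible twists with exponent sum zero. This gives the
word, and Lemma \ref{surgery} gives $3\sigma(L_0)=-48$.

(2) This is the open book of the figure eight knot in $S^3$, and
$f=f_0t_{\gamma_2}^{-2}$. The linking matrix is even and unimodular of rank two,
so it has signature zero. Hence $h(\varphi_f)-h(\varphi_0)=4$.
\end{proof}

\section{Skein objects and even links}

Let $\C$ be a finite tensor category over an algebraically closed field $\Bbbk$.
Our reference is \cite{EGNO}. We write $X^*$ for the left dual, with
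$\ev_X:X^*\otimes X\to\one$ and $\coev_X:\one\to X\otimes X^*$, and $X^{(k)}$
$(k\in\mathbb Z)$ for the iterated duals. We suppress the canonical isomorphisms
of rigid categories.

\subsection{Skein objects and their traces}

A \emph{$\C$-diagram} in a framed surface $S$ is an embedded graph with oriented
edges colored by objects and coupons colored by morphisms. Each edge and coupon
carries a continuous real lift of its counterclockwise angle from $\xi$. An edge
colored $X$ at angle $k\pi$ is read as $X^{(k)}$. The planar calculus of rigid
categories \cite{Se} evaluates the part of a diagram lying in a disk. Let
$\mathrm{Sk}(S;V)$ be the span of the diagrams with an incoming end $V$ on $I$,
modulo these local relations.

Suppose that $S$ has $r$ bands. Let $w(X)=w(X_1,\dots,X_r)$ be the object read
along the top of $D$ when a strand colored $X_j$ runs through the $j$-th band.
For $S_g$ it is
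\[
w(X)=X_1\otimes X_2\otimes X_1^*\otimes X_2^*\otimes X_3\otimes X_4\otimes
X_3^*\otimes X_4^*\otimes\cdots.
\]
Every diagram can be made to consist of parallel strands in the bands. The
relations that do not take place in $D$ are generated by pushing coupons through
bands. Thus $\mathrm{Sk}(S;V)=\int^X\Hom(V,w(X))$. We define the \emph{skein
object} as the coend
\[
A_S=\int^{X_1,\dots,X_r\in\C}w(X),\qquad i_X:w(X)\to A_S .
\]
It is a finite colimit. Every diagram defines a morphism $V\to A_S$, and for
projective $P$ we have $\Hom(P,A_S)=\mathrm{Sk}(S;P)$. Hence $A_S$ is
independent of the band decomposition, and it is functorial for embeddings of
framed surfaces fixing $I$. In particular $\Gamma_g$ acts on $A_{S_g}$, and we
write $f$ also for the action of $f$. We have
$A_{S\natural S'}=A_S\otimes A_{S'}$. The empty diagram is denoted by
$\emptyset:\one\to A_S$.

\begin{lem}\label{size}
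We have $\FP A_S=(\FP\C)^r$. If $S'$ consists of $D$ and some of the bands, then
$A_{S'}\to A_S$ is a monomorphism. In particular $\emptyset\ne0$.
\end{lem}

\begin{proof}
Let $K=\int^XX\boxtimes X^*\in\C\boxtimes\C$. For projective $P,P'$ we have
$\Hom(P\boxtimes P',K)=\Hom(P',P^*)$, and $X\boxtimes X^*\to K$ induces
$u\otimes v\mapsto u^*v$. Therefore $\FP K=\sum_X\FP(X)\FP(P_X)=\FP\C$, where
$X$ runs over the simple objects and $P_X$ is the projective cover. Moreover,
$X\boxtimes X^*\to K$ is nonzero for simple $X$, hence a monomorphism. We apply
this to $X=\one$. The object $A_S$ is obtained from $K^{\boxtimes r}$ by taking
even duals of factors, permuting them and tensoring them. These operations are
exact and preserve $\FP$.
\end{proof}

The double dual is a tensor autoequivalence. So there is a canonical isomorphism
\[
\psi:A_S\to A_S^{**},\qquad \psi\circ i_{X^{**}}=(i_X)^{**}.
\]
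Write $A=A_S$. For $u:V\otimes A\to A$ we define
\[
\Tr(u)=\ev_{A^*}\circ(\psi u\otimes\id_{A^*})\circ(\id_V\otimes\coev_A):
V\to\one .
\]
For $f\in\Gamma_g$ this gives a scalar $\Tr(f)$, and
$\Tr(f\natural f')=\Tr(f)\Tr(f')$. We put
\[
c=\Tr(t_{\gamma_1}t_{\gamma_2})\quad\text{on }S_1,\qquad
\text{so that}\quad\Tr(f_0)=c^g\quad\text{on }S_g .
\]

\subsection{Tangles colored by the center}

Let $\B=\Z(\C)$, with half-braidings $W\otimes X\to X\otimes W$. It is a braided
finite tensor category with $\FP\B=(\FP\C)^2$ \cite{EGNO}. We omit the exact
forgetful functor $\B\to\C$ from the notation.

Let $\al_S\in\B$ be the skein object of $S$ for the category $\B$. Lay a
$\B$-diagram over a $\C$-diagram, put its end to the left, and read the
crossings as half-braidings. This defines a morphism
$\rho:\al_S\otimes A_S\to A_S$. In the same way $\al_S$ is an algebra, and
$\rho$ is an action of it, compatible with mapping classes.

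The category $\B$ need not be ribbon, so we use its ribbon cover $\widetilde\B$
\cite{KT}. Let $\Theta_W$ be the natural automorphism of $W\in\B$ given by two
positive curls of opposite rotation. An object of $\widetilde\B$ is a pair
$(W,v)$ with $v\in\operatorname{Aut}(W)$ and $v^2=\Theta_W$, and morphisms
commute with $v$. This is a ribbon category with twist $v$, and the forgetful
functor to $\B$ is braided. Its pivotal structure $\pi_W:W\to W^{**}$ is a curl
composed with $v^{\pm1}$. Every $W\in\B$ is a retract of an object of
$\widetilde\B$, namely $W\oplus W$ with
$v=\left(\begin{smallmatrix}0&\Theta_W\\1&0\end{smallmatrix}\right)$.

By a \emph{tangle} we mean a $\widetilde\B$-colored ribbon graph $x$ in
$S\times[0,1]$ with incoming ends on $I$, of total color $W$. Project it to $S$
with blackboard framing, and insert powers of $\pi$ where the angles do not
match. This gives a morphism $x:W\to\al_S$ that is invariant under isotopy. We
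write $\rho(x):W\otimes A_S\to A_S$ for its action. The morphisms $x$ are
jointly epimorphic, so identities on $\al_S$ can be checked on tangles. After a
quarter turn of the square $I\times[0,1]$, we may regard the ends as lying on a
vertical segment, with the leftmost end highest. The product $x\cdot y$ is then
$x$ stacked on top of $y$.

If a strand needs an even power of $\pi$, then its twist $v$ enters only through
$\Theta$. The evaluation is then defined for all colors in $\B$, and is
dinatural with respect to all morphisms of $\B$. We call such a strand
\emph{even}. For a strand with adjacent ends $W^*\otimes W$, this means that the
closed-up blackboard diagram has odd winding number. Equivalently, the spin
structure extends over a 2-handle attached along the closed-up strand. In
$\mathbb R^3$ it means that the framing is even.

Put $F=\int^{W\in\B}W^*\otimes W$. Let $Q$ be a rectangle with $r$ disjoint
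bands in the plane, framed by the constant vector field. Then
$\al_Q=F^{\otimes r}$.

\begin{lem}\label{embed}
Let $e$ embed the disjoint union of $S\times[0,1]$ and $S'\times[0,1]$ in
$Q\times[0,1]$, preserving orientations and spin structures, and placing the
marked intervals side by side on that of $Q$. Then there is a morphism
$\al_S\otimes\al_{S'}\to\al_Q$ sending $x\otimes x'$ to $e(x\sqcup x')$ for all
tangles $x,x'$.
\end{lem}

\begin{proof}
The strands along the cores of the bands of $S$ and $S'$ need no power of $\pi$.
Since $e$ preserves spin structures, their images are even. They give a family
that is dinatural in $\B$, hence a morphism from the coend. Every tangle is a
family of core strands composed with a morphism of $\widetilde\B$, so this
morphism has the stated property.
\end{proof}

\subsection{Even links (Review)}

The coend $F$ is a Hopf algebra in $\B$, with product $m$, coproduct $\Delta$,
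and a Hopf pairing $\omega$ given by the clasp \cite{Ly}. The category $\B$ is
factorizable and unimodular \cite{ENO}. Hence $\omega$ is nondegenerate
\cite{Sh2}, and $F$ has a nonzero two-sided integral $\Lambda:\one\to F$, unique
up to a scalar \cite{Sh1}. The antipode fixes $\Lambda$, as one sees by
evaluating at $\Lambda$ the formula for the antipode in terms of integrals
\cite{BKLT}. The form $\omega(\Lambda\otimes\id)$ is a nonzero cointegral, so it
does not vanish on $\Lambda$ \cite{BKLT}. We normalize $\Lambda$ by
$\omega(\Lambda\otimes\Lambda)=1$, which determines it up to sign.

Let $L\subset S\times[0,1]$ be a framed link over whose 2-handles the spin
structure extends. Cut each component, and bring its two ends to $I$ along an
arc. The resulting strands are even, so they define a morphism from a tensor
power of $F$ to $\al_S$. Composing with copies of $\Lambda$ gives a morphism
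$[L]:\one\to\al_S$. The same can be done in the presence of a tangle.

\begin{lem}\label{slide}
The morphism $[L]$ is independent of the choices. It is unchanged when a
component of $L$, or a strand of an additional tangle, slides over a component
of $L$.
\end{lem}

\begin{proof}
This is the argument of \cite{Ly,Vi}, carried out for non-ribbon Hopf algebras
in \cite{Sa}. We isotope tangles in $\widetilde\B$, and the resulting identities
factor through $F$ because the strands are even. A doubled arc may be regarded
as a strand colored $F$. By naturality, $\Lambda$ slides along it to the
component, so the route of the arc is irrelevant. A half twist of the doubled
arc reverses the orientation of the component and applies the antipode, which
fixes $\Lambda$. Sliding a strand colored $V$ over a component multiplies
$\Lambda$ by $i_V$ on one side, and the integral property replaces $i_V$ by
$\ev_V$.
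\end{proof}

For an even link $L\subset S^3$, we obtain a scalar $\langle L\rangle$. It is
multiplicative under distant union, and it is $1$ on the zero-framed Hopf link.
By \cite[Theorem 1]{Sa}, two even links of the same signature that present the
same spin manifold are related by handle slides and by adding or deleting such
Hopf links. Therefore
\begin{equation}\label{kirby}
\langle L\rangle\text{ depends only on the presented spin manifold and on }
\sigma(L).
\end{equation}

\section{Dehn surgery formula for the trace}

In Sections 4.1 and 4.2, $g$ is even and positive, $S=S_g$, $A=A_S$ and
$\al=\al_S$.

\subsection{The skein algebra as a matrix algebra}

\begin{prop}\label{matrix}
The morphism $\al\to A\otimes A^*$ in $\C$ corresponding to the action $\rho$ is
an isomorphism.
\end{prop}

\begin{proof}
We first prove the corresponding statement for another module. Let $Q$ be the
planar surface with $g$ bands, and put $Y=\al_Q=F^{\otimes g}$. Remove from the
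boundary of the handlebody $Q\times[0,1]\subset\mathbb R^3$ a disk containing
the marked interval. The spin structure of the remaining surface has Arf
invariant $0$. Since $g$ is even, we may identify this surface with $S$,
preserving orientations and spin structures, with $I$ at the left of the removed
disk. Attaching $S\times[0,1]$ as an outer collar, we obtain from Lemma
\ref{embed} an action $\al\otimes Y\to Y$.

A longitude and a meridian of each handle form the cores of a system of bands
for $S$, and they are even strands. Their stacked product defines a morphism
$(F\otimes F)^{\otimes g}\to\al$. It is an isomorphism, since it differs from
the universal family of the coend only by braidings and curls.

The longitude runs parallel to the strand in its handle, and acts on the
corresponding factor $F$ of $Y$ by $m$. The meridian clasps that strand, and
acts by $(\omega\otimes\id)(\id\otimes\Delta)$. Identify $F\otimes F$ with
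$F\otimes F^*$ by means of $\omega$. Then the pair acts through the endomorphism
of $F\otimes F^*$ that is given on
$\Hom(V,F\otimes F^*)=\Hom(V\otimes F,F)$ by
\[
u\longmapsto m\circ(u\otimes\id_F)\circ(\id_V\otimes\Delta).
\]
This is convolution with $\id_F$, and its inverse is convolution with the
antipode. The action on $Y$ is the braided tensor product of $g$ such actions.
Hence $\al\to Y\otimes Y^*$ is an isomorphism of algebras.

We now work in $\C$. The functor $Y\otimes-$ is exact and faithful, with left
adjoint $Y^*\otimes-$, so it is monadic. Thus every module over $Y\otimes Y^*$
is of the form $Y\otimes E$. In particular $A\cong Y\otimes E$ as an
$\al$-module. By Lemma \ref{size},
\[
\FP A=(\FP\C)^{2g}=(\FP\B)^g=\FP Y .
\]
So $\FP E=1$, and $E$ is invertible. The morphism in the statement is
$\id_Y\otimes\coev_E\otimes\id_{Y^*}$, which is an isomorphism.
\end{proof}

\begin{cor}\label{schur}
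An endomorphism $z$ of $A$ commuting with all $\rho(x)$ is a scalar.
\end{cor}

\begin{proof}
By Proposition \ref{matrix}, $z\otimes\id_{A^*}=\id_A\otimes z^*$. After
subtracting an eigenvalue, we may assume that $z$ has a nonzero kernel $A'$.
Then $\id_{A'}\otimes z^*=0$, so $z=0$.
\end{proof}

\subsection{Traces and Dehn twists}

For $u:W\otimes A\to A$ and $u':V\otimes A\to A$, we abbreviate
$u\circ(\id_W\otimes u')$ to $uu'$. For $W\in\widetilde\B$ and
$b:V\otimes W\to\one$, the cyclic rotation of $b$ is
\[
\rot b=\ev_{W^*}\circ(\pi_W\otimes b\otimes\id_{W^*})\circ
(\id_{W\otimes V}\otimes\coev_W):W\otimes V\to\one .
\]

\begin{lem}\label{cyclic}
For a tangle $x$ and any $u:V\otimes A\to A$, we have
$\Tr(\rho(x)u)=\rot\Tr(u\rho(x))$.
\end{lem}

\begin{proof}
Apply the double dual to all the colors of $x$ and of a $\C$-diagram under it.
Since $\pi$ is natural and monoidal, this changes $x$ only by $\pi_W$ at its
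end. By the definition of $\psi$, it follows that
$\psi\circ\rho(x)=\rho(x)^{**}\circ(\pi_W\otimes\psi)$. Substitute this in
$\Tr(\rho(x)u)$, and move $\rho(x)$ around the closing loop by the identities
\begin{align*}
\ev_{A^*}(\rho(x)^{**}\otimes\id)&=\ev_{(W\otimes A)^*}(\id\otimes\rho(x)^*),\\
(\id_A\otimes\rho(x)^*)\coev_A&=(\rho(x)\otimes\id)\coev_{W\otimes A}.
\end{align*}
The result is $\rot\Tr(u\rho(x))$.
\end{proof}

Remove from $M_{f_0}=S^3$ a small ball around the point of the binding next to
$I$. The collar $S\times[0,1]$ lies in the complementary ball, and the ends of a
tangle lie on an equator of its boundary, which is a meridian of the binding.
The embedding of the collar preserves spin structures. By Lemma \ref{embed},
evaluation in this ball is a morphism $\al\to\one$. We denote it by
$x\mapsto\langle x\rangle$. It sends $[L]$ to $\langle L\rangle$.

\begin{prop}\label{trace}
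We have $c\ne0$, and $\langle x\rangle=c^{-g}\Tr(f_0\,\rho(x))$ for all $x$.
\end{prop}

\begin{proof}
By Proposition \ref{matrix}, every morphism $\al\to\one$ in $\C$ is of the form
$x\mapsto\Tr(u\rho(x))$ for a unique endomorphism $u$ of $A$. So we can write
$\langle x\rangle=\Tr(f_0z\rho(x))$.

In a product $x\cdot y$, carry the upper layer $x$ once around the binding. It
comes back as $f_0(x)$ below $y$, and its ends move along the equator to the
other side of those of $y$. This is an isotopy in the ball, so
$\langle x\cdot y\rangle=\rot\langle y\cdot f_0(x)\rangle$. Together with Lemma
\ref{cyclic} and $f_0\rho(x)=\rho(f_0(x))f_0$, this gives
\begin{align*}
\Tr\bigl(f_0\rho(x)z\rho(y)\bigr)
&=\rot\Tr\bigl(f_0z\rho(y)\rho(f_0(x))\bigr)
=\rot\langle y\cdot f_0(x)\rangle\\
&=\langle x\cdot y\rangle=\Tr\bigl(f_0z\rho(x)\rho(y)\bigr).
\end{align*}
Put $u=f_0(\rho(x)z-z\rho(x))$. Then $\Tr(u\rho(y))=0$ for all tangles $y$, and
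hence for $y=\id_\al$. Under $\al\cong A\otimes A^*$, the last trace is
$\ev_{A^*}(\psi u\otimes\id_{A^*})$. So $u=0$. By Corollary \ref{schur}, $z$ is
a scalar. The empty tangle now gives $1=z\Tr(f_0)=zc^g$.
\end{proof}

Let $N$ be the framed annulus with one band of winding number zero. For
$\epsilon=\pm1$, its core with framing $-\epsilon$ is an even strand. It defines
a morphism $r_\epsilon:\one\to A_N$. For an admissible curve $\gamma\subset S$,
let $R_\gamma^\epsilon:\one\to\al$ be defined by $\gamma$ with framing
$-\epsilon$.

\begin{prop}\label{twist}
There is a nonzero scalar $\kappa$ such that
$r_\epsilon=\kappa^\epsilon\,\emptyset$. For every even $g$ and every admissible
$\gamma$, we have
$\rho(R_\gamma^\epsilon)=\kappa^\epsilon\,t_\gamma^\epsilon$ on $A$.
\end{prop}

\begin{proof}
A tangle lying below the framed curve can be lifted above it by sliding over the
curve each strand that crosses $\gamma$. This applies $t_\gamma^\epsilon$ to the
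tangle. By Lemma \ref{slide},
$R_\gamma^\epsilon\cdot x=t_\gamma^\epsilon(x)\cdot R_\gamma^\epsilon$. So
$t_\gamma^{-\epsilon}\rho(R_\gamma^\epsilon)$ commutes with all $\rho(x)$, and
it is a scalar $\kappa_{\gamma,\epsilon}$.

A neighborhood of $\gamma$ joined to $I$ by a strip is a copy of $N$, and gives
a morphism $j_\gamma:A_N\to A$. Applying $\rho(R_\gamma^\epsilon)$ to the empty
diagram, which $t_\gamma$ fixes, we get
$j_\gamma r_\epsilon=\kappa_{\gamma,\epsilon}\,\emptyset$. By Lemma \ref{size},
$j_{\gamma_1}$ is a monomorphism. Hence $r_\epsilon=\kappa_\epsilon\emptyset$
for a scalar $\kappa_\epsilon$, and then
$\kappa_{\gamma,\epsilon}=\kappa_\epsilon$ for all $\gamma$ and $g$.

Finally, the link of the word $f_0t_\gamma t_\gamma^{-1}$ presents $S^3$, and it
has signature zero by Lemma \ref{surgery}. Its evaluation is $1$ by
(\ref{kirby}), and is $\kappa_1\kappa_{-1}$ by Proposition \ref{trace}. We put
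$\kappa=\kappa_1$.
\end{proof}

\subsection{The trace as a Reshetikhin-Turaev invariant}

Put $q=c^{-1}\Tr(t_{\gamma_1}t_{\gamma_2}^{-1})$, computed on $S_1$. Like $c$,
this scalar is defined by $\C$ without reference to its center. By Lemma
\ref{exist}, every framed 3-manifold can be written as $(M_f,\varphi_f+d)$.

\begin{thm}\label{main}
Let $\C$ be any finite tensor category over an algebraically closed field. Let
$(M,\varphi)=(M_f,\varphi_f+d)$ with $f\in\Gamma_g$, and let $L$ be any even
link presenting the spin structure of $\varphi$. Then $q=\kappa^2$, the integer
$p(L,\varphi)$ is even, and
\[
q^{d}\,c^{-g}\Tr(f)=\kappa^{p(L,\varphi)/2}\,\langle L\rangle .
\]
In particular, the left-hand side is an invariant $K_\C(M,\varphi)$ of framed
3-manifolds, and it coincides with the surgery invariant
$\tau_{\Z(\C)}(M,\varphi)$ defined by the right-hand side.
\end{thm}

\begin{proof}
Stabilization changes neither $(M_f,\varphi_f)$ nor $c^{-g}\Tr(f)$. So we may
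assume that $g$ is even and $g\ge8$. By (T1), $f$ is given by a word
(\ref{word}). Let $L_f$ be its link. Then
$[L_f]=R_{\delta_1}^{\epsilon_1}\cdots R_{\delta_m}^{\epsilon_m}$, and
Propositions \ref{trace} and \ref{twist} give
\begin{equation}\label{key}
\langle L_f\rangle=\kappa^{n}c^{-g}\Tr(f).
\end{equation}
Since $p(L_f,\varphi_f)=-2n$, this is the formula for $L=L_f$ and $d=0$.

For the link $L_0$ of Corollary \ref{two}, equation (\ref{key}) gives
$\langle L_0\rangle=\kappa^{24}$. Let $L$ and $L'$ be even links presenting the
same spin manifold. By Rokhlin's theorem we may assume that
$\sigma(L')=\sigma(L)-16k$ with $k\ge0$. Compare $L'$ with the distant union of
$L$ and $k$ copies of $L_0$. By (\ref{kirby}),
\[
\langle L'\rangle=\kappa^{24k}\langle L\rangle,\qquad\text{while}\qquad
p(L',\varphi)=p(L,\varphi)-48k .
\]
Also $p(L,\varphi+1)=p(L,\varphi)+4$. Hence $p(L,\varphi)$ is always even, the
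right-hand side $\tau(M,\varphi)$ is independent of $L$, and
$\tau(M,\varphi+1)=\kappa^2\tau(M,\varphi)$.

It remains to compute $q$. By the case $d=0$ and Corollary \ref{two}(2), we have
$q=\tau(S^3,\varphi_0+1)=\kappa^2$. The formula for general $d$ follows.
\end{proof}

\begin{rem}
The scalar $\kappa$ was defined by an equation in $\C$. We show in the Appendix
that it is determined by $\Z(\C)$ and the sign of $\Lambda$. By the theorem,
this sign does not affect $\tau_{\Z(\C)}$.
\end{rem}

\section{Applications}

In this section we compare $K_\C$ with the invariants defined from Heegaard
diagrams. The comparisons are made directly on the left-hand side of Theorem
\ref{main}.

\subsection{The Heegaard diagram of an open book}

Let $e_j$ be the arc of $S=S_g$ that starts on $I$, runs through the $j$-th band
from its left foot to its right foot, and returns to $I$. We take these arcs
disjoint. They cut $S$ into a disk, and so do the cocores of the bands. Thus
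$M_f$ has a Heegaard surface $\Sigma=S\cup\bar S$, the boundary of the lower
handlebody $S\times[0,1]$, with $S$ as the bottom face. The lower circles
$\eta_j$ are the doubles of the cocores. The upper circles are
$\mu_j=f(e_j)\cup\bar e_j$.

Cut along the $\eta_j$, this diagram is drawn in the plane as follows. Above
each foot on the top of $D$ there is a round hole, and the two holes of each
band are joined by a handle. The pieces of the $f(e_j)$ lie in $D$ and meet the
holes from below. The pieces of the $\bar e_j$ are parallel arcs that leave the
tops of the holes, turn clockwise around the right side of $D$, and enter $I$
from below. They are the closing strands of the trace of $w(X)$.

The plane has the orientation of $S$, which is opposite to the boundary
orientation of $\Sigma$. We read chromatic graphs in the former orientation, as
in the TQFT of \cite{CGPV}, where the lower handlebody is a cobordism to the
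empty set. We measure Kuperberg's rotation numbers in the latter. The opposite
convention would in either case replace $M$ by $-M$.

\subsection{Spherical categories}

Let $\C$ be spherical, that is, pivotal and unimodular with a two-sided modified
trace on projective objects. We recall the invariant of \cite{CGPT,CGPV}. Let
$G$ be a projective generator. Dual bases for the modified trace give a tensor
$\Omega_X=\sum_ku_k\otimes v_k\in\Hom(X,G)\otimes\Hom(G,X)$, natural in $X$. For
each projective $P$, there is a chromatic map
$\chi_P\in\operatorname{End}(P\otimes G)$ with
\begin{equation}\label{chrom}
\sum_k(\id_P\otimes v_k)\,\chi_P\,(\id_P\otimes u_k)=\id_{P\otimes X}
\qquad\text{for all }X .
\end{equation}
Add to a Heegaard diagram a small loop with a projective color $P$ and a coupon
of modified trace $1$. Color the upper circles by $G$ one after another, joining
each to an adjacent projective strand by a chromatic map. Cut along the lower
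circles, inserting $\Omega$. The modified evaluation of the resulting graph in
the sphere is the \emph{chromatic invariant}. For a fusion category of nonzero
dimension, it is the Turaev-Viro invariant normalized to be $1$ on $S^3$
\cite{CGPT}.

\begin{thm}\label{sph}
If $\C$ is spherical, then $c=q=1$, and $K_\C(M,\varphi)$ is the chromatic
invariant of $M$. Moreover, $\tau_{\Z(\C)}(M,\varphi)$ is the Lyubashenko
invariant of $M$ for $\Z(\C)$, normalized to be $1$ on $S^3$.
\end{thm}

\begin{proof}
By naturality of the pivotal structure and dinaturality of $i$, the morphism
$\psi$ is the pivotal isomorphism of $A=A_S$. So $\Tr$ is the pivotal trace.

Write $w(G)=w(G,\dots,G)$. For each band, apply $u_k$ to its left foot and
$v_k^*$ to its right foot, and sum over $k$. This gives a dinatural family
$w(X)\to w(G)$, hence a morphism $s_0:A\to w(G)$. Let $\chi$ be the endomorphism
of $P\otimes w(G)$ that applies, for each band, a chromatic map to its left foot
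and the strand immediately to the left of it. Put $s=\chi(\id_P\otimes s_0)$.

We claim that $(\id_P\otimes i_G)s=\id_{P\otimes A}$. The last band is touched
only by its own chromatic map. Slide $v_k^*$ through this band to its left foot.
Then (\ref{chrom}) removes $u_k$, $v_k$ and the chromatic map. Continuing with
the bands from last to first proves the claim.

By cyclicity of the right partial trace,
\[
\Tr(f)\,\id_P=\operatorname{ptr}_A\bigl((\id_P\otimes f\,i_G)\,s\bigr)
=\operatorname{ptr}_{w(G)}\bigl(\chi\,(\id_P\otimes s_0\,f\,i_G)\bigr).
\]
The last expression is the planar diagram of Section 5.1 colored by $G$, with
$\Omega$ inserted in the holes and one chromatic map on each upper circle. So
$\Tr(f)$ is the chromatic invariant of $M_f$. In particular $c=q=1$.

Now $\kappa=\pm1$, and we choose the sign of $\Lambda$ so that $\kappa=1$. Then
$\tau_{\Z(\C)}(M,\varphi)=\langle L\rangle$. The pivotal structure gives a
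morphism $A_N\to\one$ that fills in the annulus. It sends $\emptyset$ to $1$,
and $r_{\pm1}$ to the values of the $\mp1$-framed unknots in the ribbon category
$\Z(\C)$. So these values are $1$, and $\langle L\rangle$ is the normalized
Lyubashenko invariant.
\end{proof}

Thus, for spherical $\C$, Theorem \ref{main} is the identity for closed
manifolds proved in \cite{BCG}. For the categories arising from subfactors, it
is the main theorem of \cite{KSW}.

\subsection{The Kuperberg invariant}

Let $H$ be a finite dimensional Hopf algebra with antipode $\an$. Choose a left
integral $\Lambda_H$ and a right cointegral $\lambda_H$ with
$\lambda_H(\Lambda_H)=1$. We recall what we need of Kuperberg's construction
\cite{Ku}, in the conventions of \cite[Section 3]{CWZ}.

A framing $(b_1,b_2,b_3)$ is described on a Heegaard diagram by a vector field
$b_1$ and by \emph{twist fronts}, which are cooriented arcs recording the
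rotation of $b_2$ about $b_1$. The field $b_1$ has one singular point of index
$2$, and one saddle on each circle, with outgoing directions along the circle.
The saddle is the base point of the circle. Let $\theta_\eta(y)$ be the rotation
of the tangent of a circle $\eta$ relative to $b_1$, from the base point to $y$,
in units of a full turn. Let $\theta_\eta$ be the total rotation. Let $\nu_\eta$
be the signed number of fronts crossed by $\eta$, where the front at the base
point counts one half. The data define a framing if $\theta_\eta=\nu_\eta$ for
lower circles and $\theta_\mu=-\nu_\mu$ for upper circles.

Suppose that all total rotations are $1/2$, and that the circles meet the fronts
only at base points. Then $\Kup_H$ is computed as follows. Along each lower
circle, distribute the coproduct factors of $\Lambda_H$ to the crossings in
order. At a crossing $y$, apply $\an^{s(y)}$, where
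\[
s(y)=2\bigl(\theta_\eta(y)-\theta_\mu(y)\bigr)+\tfrac12 .
\]
Multiply the factors in order along each upper circle, and apply $\lambda_H$. We
also use that replacing $\varphi$ by $\varphi+1$ multiplies $\Kup_H(M,\varphi)$
by a nonzero constant depending only on $H$ \cite{Ku,CNW}. From now on,
$\varphi_0$ is the framing of Kuperberg's standard diagram of $S^3$, so that
$\Kup_H(S^3,\varphi_0)=1$.

\begin{thm}\label{kup}
For every finite dimensional Hopf algebra $H$ and every framed 3-manifold, we
have $\Kup_H(M,\varphi)=K_{H\text{\rm-mod}}(M,\varphi)$.
\end{thm}

\begin{proof}
\emph{Step 1: the trace.} The dual vector space of $A_S$ is $H^{\otimes2g}$,
where $h_j$ pairs with the feet $X_j,X_j^*$ of the $j$-th band by
$x\otimes x'\mapsto x'(h_jx)$. An element $h$ acts on $X^{(k)}$ by $\an^k(h)$,
transposed if $k$ is odd. Hence the transpose of $\psi$ is
$(\an^{-2})^{\otimes2g}$.

Let the arcs $f(e_j)$ cross the cocores parallel to $\xi$. For a crossing $y$,
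let $i(y)$ be the number of its band and $r(y)$ its position from the left in
that band. Let $k(y)\pi$ be the angle of the arc at $y$, where the arc starts at
angle $0$. Contracting the diagram formed by the $f(e_j)$, we see that $\Tr(f)$
is the linear trace of
\begin{equation}\label{Phi}
\Phi(h_1\otimes\dots\otimes h_{2g})=\bigotimes_j\ \prod_{y\in f(e_j)}
\an^{k(y)-2}\bigl((h_{i(y)})_{(r(y))}\bigr).
\end{equation}
Here later crossings are written to the left.

\emph{Step 2: a vector field.} In this step, angles are measured in the
orientation of the drawing in Section 5.1. Outside the holes, let $b_1$ point
upward. This gives the singular point of index $2$ at infinity.

Give the $j$-th handle coordinates $u\in[-1,1]$ and $v\in[-\pi,\pi]$. Here $u$
runs from the left hole to the right hole, and $v$ runs counterclockwise around
the left hole, with $v=0$ at its lowest point. The circle $\eta_j$ is $u=0$,
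oriented by $v$. The band of $S$ lies near $v=0$, and $\bar e_j$ runs along
$v=\pm\pi$, meeting $\eta_j$ in a point $x_j$.

The angle from $\partial_u$ to $b_1$ is $-v$ at $u=-1$, and $v-\pi$ at $u=1$. We
extend it as $\alpha(u)v-\beta(u)$. The function $\alpha$ increases from $-1$ to
$1$ on a small interval around $0$, with $\alpha(0)=0$, and is constant
elsewhere. The function $\beta$ vanishes for $u\le1/2$ and increases to
$\beta(1)=\pi$. The resulting field agrees with $\xi$ on $S$, and is continuous
outside a small disk $D_j$ around $x_j$.

Orient $\mu_j$ against $e_j$, so that it passes $x_j$ in the direction
$\partial_u$. Outside $D_j$, the angle from $b_1$ to $\eta_j$ is constant.
Starting from $D_j$, the angle from $b_1$ to $\mu_j$ changes by $\pi$ on the
handle, by $-2\pi$ along the arc around $D$, and by $(k(y)-1)\pi$ from $I$ to a
crossing $y$. So the change up to $y$ is $(k(y)-2)\pi$. When $\mu_j$ returns to
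$I$ the change is $-2\pi$, and the second arc around $D$ brings it back to zero
at $D_j$.

\emph{Step 3: the base points.} We now use the orientation of $\Sigma$, which
reverses the signs of these angles. On $D_j$ take a large multiple $z$ of
$(v-\pi)-\mathrm iu$ as a complex coordinate, with $v$ taken modulo $2\pi$. Then
$\eta_j$ runs along the real axis to the right, and $\mu_j$ runs down the
imaginary axis. On $\partial D_j$, the field is homotopic to
$-\mathrm i\bar z^2$ relative to the four points on the axes. We fill in $D_j$
with
\[
b_1=e^{-\pi\mathrm i/4}\,\overline{(z-1)(z-\mathrm i)},
\]
adjusted near $\partial D_j$ by a rotation close to $-\pi/4$. The saddles
$1\in\eta_j$ and $\mathrm i\in\mu_j$ have outgoing directions along their
circles. The point $x_j$ is the last crossing on $\eta_j$ and the first on
$\mu_j$. Following $\arg(z-1)+\arg(z-\mathrm i)$ along the axes, we find these
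rotation numbers:
\[
\begin{array}{c|cccc}
&\text{at }x_j&\text{on }\partial D_j&\text{at a crossing }y\in S&\text{total}\\
\hline
\theta_\eta&3/8&1/4&1/4&1/2\\
\theta_\mu&1/8&1/2&3/2-k(y)/2&1/2
\end{array}
\]
Join the two saddles by a twist front in the first quadrant. One circle passes
it going away from the origin and the other going toward the origin. So it can
be cooriented with $\nu_{\eta_j}=1/2$ and $\nu_{\mu_j}=-1/2$, and we obtain a
framing $\varphi'_f$ of $M_f$.

The table gives $s(x_j)=1$ and $s(y)=k(y)-2$. Let
$\boldsymbol\Lambda=\Lambda_H^{\otimes2g}$ and
$\boldsymbol\lambda=\lambda_H^{\otimes2g}$. By (\ref{Phi}) and Radford's trace
formula \cite{Ra} for $H^{\otimes2g}$,
\[
\Kup_H(M_f,\varphi'_f)=\boldsymbol\lambda\bigl(\an(\boldsymbol\Lambda_{(2)})\,
\Phi(\boldsymbol\Lambda_{(1)})\bigr)=\Tr(f).
\]

\emph{Step 4: the framing.} The diagrams for $f$ and $f_0$ differ only by
applying $ff_0^{-1}$ to the upper circles inside $S$, where $b_1=\xi$ and there
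are no fronts. Kuperberg extends the framing over each handlebody using only the
data on $\Sigma$ and the circles of that handlebody. So $\varphi'_f$ is obtained
from $\varphi'_{f_0}$ by the regluing of Section 2. Write
$\varphi'_{f_0}=\varphi_0+e$. Then $\varphi'_f=\varphi_f+e$, by the remark after
Lemma \ref{surgery}.

Let $q'$ be the constant by which $\Kup_H$ is multiplied when the framing
increases by $1$. Taking $f=f_0$ gives $q'^{\,e}=c^g$. Hence
$\Kup_H(M_f,\varphi_f)=c^{-g}\Tr(f)$ for all $f$. Corollary \ref{two}(2) now
gives $q'=q$, and the theorem follows.
\end{proof}

The center of $H$-mod is the category of modules over the quantum double of $H$.
For this category, $\langle L\rangle$ is the Hennings type evaluation of even
links introduced in \cite{Sa}. So part (1) below is Sawin's conjecture, with the
correspondence between framings, which he left open, made explicit. Part (2)
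answers \cite[Question 1.1]{CNW}.

\begin{cor}\label{final}
Let $H$ be a finite dimensional Hopf algebra and $(M,\varphi)$ a framed
3-manifold.

{\rm(1)} For every even link $L$ presenting the spin structure of $\varphi$, we
have $\Kup_H(M,\varphi)=\kappa^{p(L,\varphi)/2}\langle L\rangle$, where
$\langle L\rangle$ is computed from the quantum double of $H$.

{\rm(2)} $\Kup_H(M,\varphi)$ depends only on the tensor category $H$-{\rm mod},
and even only on its braided center.
\end{cor}

\begin{proof}
Combine Theorems \ref{main} and \ref{kup}. For the last clause, use Proposition
\ref{morita} below.
\end{proof}

Part (2) holds over any field, since the Kuperberg invariant is unchanged by
extension of scalars.

\appendix
\section{Appendix}

In this Appendix we show that the right-hand side of Theorem \ref{main},
including its framing correction, is an invariant of the center.

\begin{prop}\label{morita}
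If $\Z(\C)$ and $\Z(\C')$ are equivalent as braided tensor categories, then
$K_\C=K_{\C'}$.
\end{prop}

\begin{proof}
The categories $\C$ and $\C'$ are Morita equivalent
\cite[Theorem 8.12.3]{EGNO}. So there is an indecomposable finite multitensor
category $\E=\bigoplus_{i,j\in\{0,1\}}\E_{ij}$ with $\E_{00}=\C$ and
$\E_{11}=\C'$. The restrictions from $\Z(\E)$ to $\Z(\C)$ and $\Z(\C')$ are
braided equivalences \cite{KZ}. We use them to identify the centers and their
integrals. By Theorem \ref{main}, it is enough to show that $\kappa=\kappa'$.

Put $A'=\int^{X\in\E_{01}}X\otimes X^*\in\C$. This is the skein object of the
annulus $N$ when its outer region is labeled $0$ and its inner region is labeled
$1$. For a simple $X\in\E_{01}$, the loop colored $X$ along the core defines
$\ell=i_X\circ\coev_X:\one\to A'$. As in Lemma \ref{size}, $i_X$ is a
monomorphism, so $\ell\ne0$.

Add the core of $N$ with framing $-1$, colored by $\Lambda$, parallel to this
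loop. If it lies outside the loop, it lies in an empty annulus labeled $0$, and
Proposition \ref{twist} for $\C$ gives $\kappa\ell$. If it lies inside, the same
proposition for $\C'$ gives $\kappa'\ell$. For $W\in\Z(\E)$, the half-braiding
$W\otimes X\cong X\otimes W$ and the dinaturality of $i$ move a strand colored
$W$ from one side of the loop to the other. So the two positions give the same
morphism, and $\kappa=\kappa'$.
\end{proof}

\end{document}
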